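\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\const}{const}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}

\title[Nonuniqueness in the inverse potential problem]{Nonuniqueness in the exterior inverse problem of potential theory and in the normal matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the normal matrix model with polynomial potential, the eigenvalues fill a domain whose harmonic moments are the coefficients of the potential. Recovering this domain is a form of the exterior inverse problem of potential theory. That problem goes back to Novikov, and asks whether two solid homogeneous bodies with the same potential outside their union must coincide.

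We prove that the answer is negative in every dimension $N\geq2$. Infinitely many topological balls with real analytic boundaries can have the same exterior potential. Any finite number of such balls can be quadrature domains for the same finite sum of positive point masses. In the plane we obtain arbitrarily many univalent polynomials with the same moments, and arbitrarily many polynomial curves with the same exterior harmonic moments. Each of these curves bounds a limiting eigenvalue domain for one and the same potential.

We also show that one of the two bodies can be star-shaped, and we determine all limits in measure of pairs of solid bodies with the same exterior potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the normal matrix model whose eigenvalues are confined to a compact cut-off $D\subset\C$ and have the joint distribution
\begin{equation}\label{model}
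\frac1{Z_n}\prod_{i<j}|\lambda_i-\lambda_j|^2\prod_{j=1}^n\chi_D(\lambda_j)e^{-n\mathcal V(\lambda_j)}\,d\lambda,
\end{equation}
where
\begin{equation}\label{potential}
\mathcal V(z)=\frac1{t_0}\left(|z|^2-2\re V(z)\right),\qquad V(z)=\sum_{l=1}^{d+1}\frac{t_l}{l}z^l .
\end{equation}
Kostov, Krichever, Mineev-Weinstein, Wiegmann and Zabrodin \cite{KKMWZ} predicted that for large $n$ the eigenvalues spread uniformly over a domain $\Omega\ni0$ with
\begin{equation}\label{moments}
|\Omega|=\pi t_0,\qquad \frac1{2\pi i}\int_{\partial\Omega}\frac{\ov z}{z^l}\,dz=t_l,\quad l\geq1,
\end{equation}
where $t_l=0$ for $l>d+1$. Elbau and Felder \cite{EF} proved this for small $t_0$, when $\mathcal V$ has a unique nondegenerate minimum in $D$, at the origin. The boundary is then a \emph{polynomial curve} of degree $d$: the conformal map from $\{|\zeta|>1\}$ to its exterior has the form $r\zeta+a_0+a_1\zeta^{-1}+\dots+a_d\zeta^{-d}$.

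For cubic potentials, Bleher and Kuijlaars \cite{BK} and Bleher and Silva \cite{BS} followed $\Omega$ until a cusp forms, and constructed a mother body for it. Already in that case \eqref{moments} is an algebraic system with several solutions, one of which is selected by continuity in the parameters. It is natural to ask whether at most one solution can give a Jordan domain, so that the data \eqref{moments} determine $\Omega$ without any smallness assumption.

This is a version of a much older question. Let $N\geq2$, let $\Gamma$ be the fundamental solution of $-\Delta$ in $\R^N$, and write $U^\mu=\Gamma*\mu$ and $U^A=\Gamma*\chi_A$. In the plane $\Gamma(z)=-\frac1{2\pi}\log|z|$. We call two bounded open sets \emph{equipotential} if
\begin{equation}\label{equipotential}
U^{\Omega_1}(x)=U^{\Omega_2}(x),\qquad x\in\R^N\setminus(\Omega_1\cup\Omega_2).
\end{equation}
A ball and a suitable concentric shell are equipotential, so cavities have to be excluded. A bounded domain is called \emph{solid} if it is the interior of its closure and the complement of its closure is connected. The \emph{exterior inverse problem of potential theory} is the following question.
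\begin{quote}
Do two equipotential solid domains necessarily coincide?
\end{quote}

In 1938 Novikov \cite{Nov} proved that they do if both are star-shaped with respect to a common point. Shahgholian \cite{Sha} proved it when their intersection is convex, and Gardiner and Sj\"odin \cite{GSj} when one of them is convex. In the other direction, Sakai \cite{Sak78} found two Jordan domains with the same moments, see also \cite{SB,Zal}. Those examples concern the potential near infinity and do not settle \eqref{equipotential}. The general question is discussed in \cite{Zal,Isa,Gus90,GSh}, and it is recorded as a long-standing open problem in \cite{GSj}.

Its algebraic special case asks whether a quadrature identity with finitely many nodes determines a simply connected domain \cite{GSh,AHT}. With a single node, this is the injectivity of the moment map on univalent polynomials. Here local injectivity and results in low degree are available \cite{Ull,KT}.

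In this paper we answer all of these questions in the negative. We are not aware of an earlier counterexample to any of them.

The mechanism is as follows. Remove a small ball $H_1$ from a domain, and let its mass flow to the outer boundary, where it forms a thin layer. The exterior potential does not change. Do the same with a ball $H_2$ in a second copy of the domain. If the balls are well placed, each layer is thicker than the other one somewhere. Now join $H_1$ to the exterior by a narrow tunnel which ends where the \emph{second} layer is the thicker one. The whole tunnel, including its mouth, lies in the interior of the second domain. Its effect on the potential can therefore be reproduced exactly by a small smooth deformation of the second domain. We then open $H_2$ in the same way, with a much narrower tunnel, and obtain two topological balls.

The tools are classical. The layer is produced by partial balayage, due to Sakai \cite{Sak82} and Gustafsson and Sakai \cite{GSa}, and in geophysics to Zidarov \cite{Zid}. Our description of the layer is a variant of Schaeffer's stability theorem \cite{Sch} and rests on Caffarelli's regularity theory. The use of Runge's theorem to reach quadrature domains of finite order follows Gustafsson \cite{Gus83}. The new step is to use each of the two domains to absorb a change in the topology of the other.

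\section{Statement of main results}

By a \emph{smooth ball} we mean the image of the open unit ball under a diffeomorphism of $\R^N$. If its boundary is also a real analytic hypersurface, we call it an \emph{analytic ball}. These domains are solid.

\subsection{The exterior inverse problem and quadrature domains}

\begin{thm}\label{thm_quadrature}
Let $N\geq2$ and $k\geq2$. There exist distinct analytic balls $\Omega_1,\dots,\Omega_k\subset\R^N$ and a measure
\begin{equation}\label{atoms}
\mu=\sum_{l=1}^M c_l\delta_{a_l},\qquad c_l>0,\quad a_l\in\Omega_1\cap\dots\cap\Omega_k,
\end{equation}
such that $U^{\Omega_j}=U^\mu$ on $\R^N\setminus\Omega_j$ for every $j$. In particular, the domains are pairwise equipotential, and
\begin{equation}\label{quadrature}
\int_{\Omega_j}f\,dx=\sum_{l=1}^Mc_lf(a_l)
\end{equation}
for every integrable harmonic function $f$ on $\Omega_j$. The union of any two of the domains is star-shaped.
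\end{thm}

By the last statement, no two of the domains enclose a hole between them. Theorem~\ref{thm_quadrature} is proved in Section~\ref{sec_keyholes}. If we do not ask for finitely many nodes, the number of solutions need not even be finite.

\begin{thm}\label{thm_infinite}
For every $N\geq2$ there is an infinite sequence of distinct, pairwise equipotential analytic balls in $\R^N$.
\end{thm}

\subsection{Harmonic moments and the normal matrix model}

In the plane, all the nodes can be merged into one.

\begin{thm}\label{thm_polynomials}
For every $k\geq2$ there exist distinct polynomials $f_1,\dots,f_k$ of the same degree, univalent in a neighborhood of the closed unit disc $\ov{\mathbb D}$ and normalized by $f_j(0)=0$, $f_j'(0)>0$, for which the moments
$$
\int_{f_j(\mathbb D)}z^l\,dA(z),\qquad l=0,1,2,\dots,
$$
do not depend on $j$.
\end{thm}

Placing the node at infinity answers the question about \eqref{moments}, on an open set of parameters.

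\begin{thm}\label{thm_droplets}
For every $k\geq2$ there exist $d$ and a nonempty open set $\mathcal T\subset(0,\infty)\times\C^{d+1}$ with the following property. For each $(t_0,\dots,t_{d+1})\in\mathcal T$ there are distinct Jordan domains $\Omega_1,\dots,\Omega_k$, containing the origin and bounded by analytic polynomial curves of degree $d$, which all satisfy \eqref{moments}.

Moreover, each $\ov\Omega_j$ has a compact neighborhood $D_j$ such that $(\pi t_0)^{-1}\chi_{\Omega_j}dA$ is the limiting eigenvalue distribution of \eqref{model}--\eqref{potential} with cut-off $D_j$.
\end{thm}

Thus the time $t_0$ and the conserved quantities $t_1,t_2,\dots$ of Laplacian growth do not determine the growing domain, even among polynomial curves. We do not estimate the smallest possible degree. Theorems~\ref{thm_polynomials} and \ref{thm_droplets} are proved in Section~\ref{sec_polynomials}.

\subsection{The extent of the nonuniqueness}

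The theorems of Novikov and of Gardiner and Sj\"odin suggest that uniqueness might hold as soon as one of the domains is star-shaped. This is false.

\begin{thm}\label{thm_star}
For every $N\geq2$ there are two distinct equipotential analytic balls in $\R^N$, one of which is star-shaped.
\end{thm}

Our last result shows that, up to sets of small measure, solidity places no restriction at all on an equipotential pair.

\begin{thm}\label{thm_density}
Let $N\geq2$, and let $A_1,A_2$ be measurable sets whose closures lie in an open ball $B\subset\R^N$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $U^{A_1}=U^{A_2}$ almost everywhere outside $A_1\cup A_2$.
\item For every $\ep>0$ there are distinct equipotential solid domains $\Omega_1,\Omega_2\subset B$, with real analytic boundaries, such that $|\Omega_j\triangle A_j|<\ep$ for $j=1,2$.
\end{enumerate}
\end{thm}

Taking $A_1=A_2$, we see that every bounded measurable set is a limit of solid domains which are not determined by their potential. Taking a ball and a shell, we see that a solid domain arbitrarily close in measure to a ball can have a solid partner far from that ball. Theorems~\ref{thm_infinite}, \ref{thm_star} and \ref{thm_density} are proved in Section~\ref{sec_tunnels}.

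\subsection{Relation to the mother body problem}

A mother body of $\Omega$, in the sense used in \cite{BS}, is a positive measure $\mu$ whose support is a null subset of $\Omega$ with connected complement, such that $U^\Omega=U^\mu$ outside $\Omega$ and
\begin{equation}\label{inequality}
U^\Omega\leq U^\mu\quad\text{everywhere}.
\end{equation}
A mother body does determine its domain. Indeed, if $\Omega_1$ and $\Omega_2$ share one, then $U^{\Omega_2}-U^{\Omega_1}$ is subharmonic in $\Omega_1$ and nonpositive outside. Hence it is nonpositive everywhere, and by symmetry it vanishes.

The measure \eqref{atoms} meets all the other requirements for every $\Omega_j$. So Theorem~\ref{thm_quadrature} shows that \eqref{inequality} cannot be dropped, even for analytic balls.

\subsection{Setup for the remainder of the paper}

Section~\ref{sec_layer} describes how a smooth domain absorbs a small signed measure. This is the only analytic input. In Section~\ref{sec_keyholes} we build $k$ domains with a common positive measure, and in Section~\ref{sec_polynomials} we turn them into polynomial ones. Section~\ref{sec_tunnels} depends only on Section~\ref{sec_layer}, and its Lemma~\ref{lem_split} is the shortest route to a counterexample.

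\section{Growth of a thin layer}\label{sec_layer}

A \emph{regular set} is a nonempty bounded open set lying locally on one side of its $C^\infty$ boundary. When $N=2$ we also admit the complement of the closure of such a set. A \emph{regular domain} is a connected regular set.

For a regular domain $\Omega$, let $n$ be the outer unit normal and $P(x,y)$ the Poisson kernel. Let $\mathcal G\nu$ be the Green potential of a measure $\nu$, extended by zero outside $\Omega$. If $\Omega$ is unbounded, these refer to the domain $\Omega\cup\{\infty\}$ on the sphere. For a signed measure $\tau$ we put
$$
\|\tau\|=\sup\left\{\left|\int\varphi\,d\tau\right|\;:\;|\varphi|\leq1,\ |\nabla\varphi|\leq1\right\}.
$$
This is at most the total variation. By the Arzel\`a--Ascoli theorem, weak convergence of bounded measures on a fixed compact set implies convergence in this norm.

\begin{prop}\label{prop_layer}
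Let $\Omega$ be a regular domain, $K\subset\Omega$ a compact set and $K'$ a neighborhood of $K$. Let $\sigma\neq0$ be a finite positive measure on $K$. If $\Omega$ is unbounded, we also allow $\sigma=\delta_\infty$. Put $g(y)=\int P(x,y)\,d\sigma(x)$.

For every $\eta>0$ there is $\delta>0$ with the following property. Suppose
\begin{equation}\label{admissible}
\nu=\ep(\sigma+\tau),\qquad 0<\ep<\delta,\quad \supp\tau\subset K,\quad\|\tau\|<\delta .
\end{equation}
Then there are a smooth function $h>0$ on $\partial\Omega$ and a function $w$ such that:
\begin{enumerate}[label=(\alph*)]
\item $|h/\ep-g|\leq\eta$ and $h+|\nabla h|\leq\eta$, and
$$
\Omega'=\Omega\cup\{y+sn(y)\;:\;y\in\partial\Omega,\ 0\leq s<h(y)\}
$$
is a regular domain with real analytic boundary;
\item $\Delta w=\chi_{\Omega'\setminus\Omega}-\nu$ in $\R^N$, $w=0$ outside $\Omega'$, and $|\Omega'\setminus\Omega|$ is the total mass of $\nu$;
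\item $w-\mathcal G\nu$ is continuous with values in $[0,\eta]$, and $w\geq0$ outside $K'$.
\end{enumerate}
\end{prop}

We write $\Omega'=\Omega\oplus\nu$ and call it a \emph{thickening} of $\Omega$. It contains $\ov\Omega$ and is the image of $\Omega$ under a diffeomorphism of $\R^N$. If $\Omega$ is bounded, then $w$ has compact support, so $w=U^\nu-U^{\Omega'\setminus\Omega}$. Therefore
\begin{equation}\label{absorb}
U^{\Omega\oplus\nu}=U^\Omega+U^\nu\qquad\text{outside }\Omega\oplus\nu .
\end{equation}
Since $\eta$ is arbitrary, a thickening can be made to preserve any finite list of conditions that are stable under $C^1$-small deformations of the boundary. We use this repeatedly.

For the proof we need the following theorem of Caffarelli \cite{Caf77,Caf98}, in which the analyticity is due to Kinderlehrer and Nirenberg \cite{KN}. See also \cite[Chapters 4 and 6]{PSU}.

\begin{thm}\label{thm_caffarelli}
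For every $\eta>0$ there is $\theta_0>0$ with the following property. Suppose that $v\geq0$ solves $\Delta v=\chi_{\{v>0\}}$ in the unit ball and satisfies $|v-\frac12(x_N)_+^2|\leq\theta_0$ there. Then in the ball of radius $1/2$ the set $\{v>0\}$ is the region above the graph of a real analytic function whose gradient is at most $\eta$.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop_layer}]
The function $g$ is smooth, and it is positive by Hopf's lemma. Put $\gamma(y)=\int P(x,y)\,d\nu(x)$. Since $P$ is smooth near $K\times\partial\Omega$,
\begin{equation}\label{gamma}
|\gamma/\ep-g|\leq C\delta,\qquad \Delta\mathcal G\nu=\gamma\,dS-\nu,
\end{equation}
where $dS$ is the surface measure on $\partial\Omega$.

We may assume that $K'$ is open and relatively compact in $\Omega$. On $\partial K'$ the function $\mathcal G\sigma$ has a positive lower bound, while $|\mathcal G\tau|\leq C\delta$. By the maximum principle, $\mathcal G\nu\geq0$ outside $K'$ when $\delta$ is small.

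Fix $s_0>0$ so that $x=y+sn(y)$ defines coordinates for $|s|<2s_0$, and set $\Omega_0=\Omega\cup\{0\leq s<s_0\}$. Let $\mathcal H$ be the space of functions in $H^1_{\rm loc}(\R^N)$ that have finite Dirichlet integral and vanish outside $\Omega_0$. This is $H^1_0(\Omega_0)$ in the bounded case, and an inversion reduces the unbounded case to that one. Put $F=\gamma\,dS-\chi_{\Omega_0\setminus\Omega}$, and let $v$ minimize
$$
\frac12\int|\nabla v|^2\,dx-\langle F,v\rangle
$$
among the nonnegative elements of $\mathcal H$.

We locate $\{v>0\}$ with barriers. For $a,b$ near $1$, define
$$
v_{a,b}=\frac a2\big(\ep b\,g(y)-s\big)_+^2\qquad\text{for }s\geq0 .
$$
Extend it to $\Omega$ as the bounded harmonic function with the same boundary values. This extension is positive, and it is $O(\ep^2)$ together with its normal derivative. A direct computation gives
$$
-\Delta v_{a,b}=\big(\ep ab\,g+O(\ep^2)\big)\,dS-\big(a+O(\ep)\big)\chi_{\{0<s<\ep bg\}} .
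$$
Fix a small $\theta>0$. Let $v^+$ correspond to $a=1-\theta$, $ab=1+\theta$, and let $v^-$ correspond to $a=1+\theta$, $ab=1-\theta$. If $\delta$ is small enough, \eqref{gamma} shows that $-\Delta v^+\geq F$ in $\Omega_0$, and that $-\Delta v^-\leq F$ on $\{v^->0\}$.

The function $\zeta=(v-v^+)_+$ belongs to $\mathcal H$, and $v-\zeta\geq0$. Hence
$$
\int\nabla v\cdot\nabla\zeta\,dx\leq\langle F,\zeta\rangle\leq\int\nabla v^+\cdot\nabla\zeta\,dx,
$$
which forces $\zeta=0$. The function $\zeta=(v^--v)_+$ vanishes where $v^-=0$, and comparing $v$ with $v+\zeta$ gives $\zeta=0$ in the same way. Thus
\begin{equation}\label{squeeze}
v^-\leq v\leq v^+ .
\end{equation}

In particular, $v$ is bounded away from zero near $\ov\Omega$, so $-\Delta v=F$ there. Outside $\ov\Omega$ it solves the classical obstacle problem $\Delta v=\chi_{\{v>0\}}$, and it vanishes near $\partial\Omega_0$. So $v$ is continuous, and with $\Omega'=\{v>0\}$ we have
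\begin{equation}\label{laplace_v}
\Delta v=\chi_{\Omega'\setminus\Omega}-\gamma\,dS\quad\text{in }\R^N,\qquad 0\leq v\leq C\ep^2 .
\end{equation}

Given $y_0\in\partial\Omega$, put $r=\ep g(y_0)/2$ and $x_0=y_0+2rn(y_0)$. The function $r^{-2}v(x_0+rx)$ solves the obstacle problem in the unit ball. By \eqref{squeeze}, it differs from $\frac12(-x\cdot n(y_0))_+^2$ by $O(\theta+\ep)$, uniformly in $y_0$. Also by \eqref{squeeze}, the normal segment over $y_0$ can meet $\partial\Omega'$ only within distance $O(\theta r)$ of $x_0$.

For small $\theta$ and $\delta$, Theorem~\ref{thm_caffarelli} now shows that $\partial\Omega'$ is real analytic and meets this segment exactly once, at an angle as close to $\pi/2$ as we wish. This proves (a).

Finally, set $w=\mathcal G\nu+v$. Then (c) and the equation in (b) follow from \eqref{gamma} and \eqref{laplace_v}. Near infinity, $v$ either vanishes or is a bounded harmonic function in the plane. So $\Delta v$ has total mass zero, and $|\Omega'\setminus\Omega|=\int\gamma\,dS$ is the total mass of $\nu$.
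\end{proof}

\section{Keyhole domains. Proof of Theorem \ref{thm_quadrature}}\label{sec_keyholes}

In this section $G$ is either the open unit ball of $\R^N$ or, for $N=2$, the exterior of the closed unit disc. The second case is needed in Section~\ref{sec_polynomials}.

\subsection{The geometry}

Identify $\C$ with a coordinate plane of $\R^N$. When $G$ is the ball, consider the disjoint arcs
$$
\ell_j=\left\{t\,e^{2\pi i(t+j/k)}\;:\;\tfrac12\leq t\leq\tfrac32\right\},\qquad j=1,\dots,k .
$$
The arc $\ell_j$ starts at $x_j=-\frac12e^{2\pi ij/k}$ and crosses $\partial G$ once, transversally, at $y_j=e^{2\pi ij/k}$. The Poisson kernel is a constant multiple of $(1-|x|^2)|x-y|^{-N}$, and among $x_1,\dots,x_k$ the point $x_j$ is the farthest from $y_j$. Therefore
\begin{equation}\label{poisson}
P(x_j,y_j)<P(x_i,y_j),\qquad i\neq j .
\end{equation}
In the exterior case we replace $\ell_j$ and $x_j$ by their reflections in the unit circle, which preserves \eqref{poisson}.

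Choose bounded open neighborhoods $V_j$ of $\ell_j$, with disjoint closures that avoid the origin. Take them so thin that $P(x_j,\cdot)<P(x_i,\cdot)$ on $\ov V_j\cap\partial G$ for $i\neq j$. We say that regular domains $D_1,\dots,D_k$ are \emph{in position} if each is the image of $G$ under a diffeomorphism of $\R^N$ and the following hold.
\begin{enumerate}[label=(P\arabic*)]
\item $\ov D_j\cap\ov V_j\subset D_i$ for $i\neq j$.
\item $\ov G\setminus V_j\subset D_j$, and every point of $\ov D_j$ has distance less than $1/4$ from $G$.
\item At each point of $\partial D_j\setminus V_j$, the ray from the origin crosses $\partial D_j$ transversally. It leaves $D_j$ there if $G$ is the ball, and enters $D_j$ otherwise.
\end{enumerate}
These conditions survive sufficiently small thickenings.

\begin{lem}\label{lem_position}
Suppose that $D_1,\dots,D_k$ are in position and $i\neq j$. Then every ray from the origin meets $\partial(D_i\cup D_j)$ exactly once. If $N=2$, then $D_1\cap\dots\cap D_k$ is connected.
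\end{lem}

\begin{proof}
Let $x\in\partial(D_i\cup D_j)$. If $x\in\partial D_i$, then $x\notin V_i$ by (P1), so (P3) applies at $x$. The same holds for $j$. Hence a ray crosses $\partial(D_i\cup D_j)$ in the same sense at every point where it meets it. By (P2) it does meet it, and the first claim follows.

Let $N=2$ and $K_j=\ov\C\setminus D_j$, where $\infty$ is added to $D_j$ in the exterior case. These are closed Jordan regions. By the first claim, the sets $K_i\cap K_j$ are connected, and they all contain $\infty$ or all contain $0$. So $(K_1\cup\dots\cup K_m)\cap K_{m+1}$ is connected for every $m<k$.

Janiszewski's theorem says that if two closed subsets of the sphere have connected intersection and neither separates two given points, then their union does not separate these points. By induction, the complement of $K_1\cup\dots\cup K_k$ is connected.
\end{proof}

\subsection{A common positive measure}

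\begin{prop}\label{prop_keyholes}
There exist regular domains $D_1,\dots,D_k$ in position, with $x_j\notin\ov D_j$, a positive measure $\mu$ equal to $\chi_G$ outside $\bigcup V_j$, and bounded continuous functions $w_j$ such that
\begin{equation}\label{common}
\Delta w_j=\chi_{D_j}-\mu\quad\text{in }\R^N,\qquad w_j=0\quad\text{outside }D_j .
\end{equation}
\end{prop}

The domains are distinct, because $x_j\in D_i$ for $i\neq j$ by (P2).

\begin{proof}
For a small $c>0$ there are smooth functions $\psi_j\geq0$ with the following properties: $|\Delta\psi_j|\leq1$, $\psi_j=0$ on an open neighborhood $V_j'$ of $\ell_j$, and $\psi_j=c$ outside a compact subset of $V_j$. Let $H_j$ be the closed ball of volume $\ep$ centered at $x_j$, where $\ep$ is so small that $H_j\subset V_j'\cap G$.

For $m=0,1,\dots,k$ we construct domains $D_1,\dots,D_k$ in position, a positive measure $\mu$ equal to $\chi_G$ outside $V_1\cup\dots\cup V_m$, and bounded continuous functions $w_i$ vanishing outside $D_i$, such that:
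\begin{enumerate}[label=(\Alph*)]
\item for $i\leq m$, we have $\Delta w_i=\chi_{D_i}-\mu$ and $x_i\notin\ov D_i$;
\item for $i>m$, we have $\Delta w_i=\chi_{D_i}-\mu-\chi_{H_i}$ and $\ov G\subset D_i$, the arc $\ell_i$ meets $\partial D_i$ exactly once and transversally, and $0\leq w_i<c$ on $\ov V_i$.
\end{enumerate}
The case $m=k$ is the proposition.

For $m=0$, take $\mu=\chi_G$ and $D_i=G\oplus\chi_{H_i}$. Let $w_i$ be the function given by Proposition~\ref{prop_layer} with $\sigma=\delta_{x_i}$. The $i$th layer has thickness $\ep(P(x_i,\cdot)+o(1))$, so (P1) follows from the choice of the $V_j$. The function $\mathcal G\chi_{H_i}$ is nonnegative and tends to zero uniformly. So the remaining conditions hold for small $\eta$ and $\ep$. We now fix $\ep$.

Assume that stage $m<k$ is complete, and put $j=m+1$.

\emph{Step 1: we redistribute $\mu$ so that it agrees with $\chi_{D_j\setminus H_j}$ near $\ell_j$.}
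Set $\phi=(w_j-\psi_j)_+$ in $V_j$ and $\phi=0$ elsewhere. By (B), $\phi$ is continuous, has compact support in $V_j\cap\ov D_j$, and equals $w_j$ on $V_j'$. Put $\mu'=\mu+\Delta\phi$. Then
\begin{equation}\label{filled}
\mu'=\chi_{D_j}-\chi_{H_j}\geq0\qquad\text{on }V_j' .
\end{equation}

On $V_j\setminus H_j$ we use Kato's inequality $\Delta u_+\geq\chi_{\{u>0\}}\Delta u$, which is valid when $\Delta u$ is locally integrable. There $\mu=\chi_G$, and $\{\phi>0\}\subset D_j$. So
$$
\mu'\geq\chi_G+\chi_{\{\phi>0\}}\big(1-\chi_G-\Delta\psi_j\big)\geq0\qquad\text{on }V_j\setminus H_j .
$$
Hence $\mu'$ is a positive measure.

Replace $\mu$ by $\mu'$ and each $w_i$ by $w_i-\phi$. The equations in (A) and (B) are preserved. By (P1), each $w_i$ still vanishes outside $D_i$. For $i\neq j$ nothing has changed on $\ov V_i$. The new $w_j$ vanishes on all of $V_j'$.

\emph{Step 2: we cut a keyhole in $D_j$.}
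Let $H'\subset H_j$ be the concentric closed ball with $|H_j\setminus H'|=\ep'$. Push a thin finger into $D_j$ along $\ell_j$, and inflate its tip until it contains $H'$. This gives a regular domain $D_j'\subset D_j\setminus H'$, which is the image of $D_j$ under a diffeomorphism supported in $V_j'$. The volume of
$$
T=D_j\setminus(D_j'\cup H')
$$
can be made as small as we like. Put
$$
\nu=\chi_{H_j\setminus H'}-\chi_T,\qquad \mu''=\mu'+\nu .
$$
The measure $\nu$ is supported in $V_j'$. By \eqref{filled}, $\mu''=\chi_{D_j'}$ on $V_j'$, so $\mu''$ is positive. The function $w_j$ vanishes outside $D_j'$, and
$$
\Delta w_j=\chi_{D_j}-\mu'-\chi_{H_j}=\chi_{D_j'}-\mu'' .
$$
So $D_j'$ satisfies (A).

\emph{Step 3: the other domains absorb $\nu$.}
Let $i\neq j$. By (P1), $\nu$ is supported in the compact subset $K=\ov D_j\cap\ov V_j$ of $D_i$. Let $K'$ be a neighborhood of $K$ that avoids $\ov V_i$, and let $\sigma$ be the uniform probability measure on $\partial H_j$. If $\ep'$ is small and $|T|\leq(\ep')^2$, then $\nu$ has the form \eqref{admissible}.

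Replace $D_i$ by $D_i\oplus\nu$, and add to $w_i$ the function $w$ of Proposition~\ref{prop_layer}. The equations in (A) and (B) now hold with $\mu''$. Since $\nu$ has a bounded density, carried by a set of small volume, $w$ is continuous and uniformly small. It is also nonnegative on $\ov V_i$. Hence the bounds $0\leq w_i<c$ in (B) persist.

Step 2 changed $D_j$ only by removing a relatively compact part of $V_j$, so it preserved (P1)--(P3). All the geometric conditions then survive the thickenings when $\ep'$ is small. This completes stage $m+1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_quadrature}}

Let $G$ be the ball. By \eqref{common}, $U^{D_j}=U^\mu$ outside $D_j$, and $\mu$ is supported in $\bigcap\ov D_j$. The origin belongs to every $D_j$. For a small $\ep_1>0$, put
$$
D_j^1=D_j\oplus\ep_1\delta_0,\qquad \mu_1=\mu+\ep_1\delta_0 .
$$
Then $U^{D^1_j}=U^{\mu_1}$ outside $D_j^1$, and $K=\supp\mu_1$ is a compact subset of every $D_j^1$.

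Let $\delta$ be given by Proposition~\ref{prop_layer} for all these domains, with $\sigma=\delta_0$, and fix $\ep_2<\delta$. Choose a finite sum $\mu_2$ of positive point masses on $K$ with $\|\mu_2-\mu_1\|<\ep_2\delta$. Define
$$
\Omega_j=D_j^1\oplus(\ep_2\delta_0+\mu_2-\mu_1).
$$
These are distinct analytic balls in position. By \eqref{absorb}, outside $\Omega_j$ the potential $U^{\Omega_j}$ equals that of $\mu_2+\ep_2\delta_0$. This measure has the form \eqref{atoms}, and from now on we call it $\mu$. The pairwise unions are star-shaped by Lemma~\ref{lem_position}.

It remains to check \eqref{quadrature}. Let $\rho$ be the distance to $\partial\Omega_j$. Near the boundary, $w=U^\mu-U^{\Omega_j}$ is smooth in $\ov\Omega_j$ and has zero Cauchy data. So $w=O(\rho^2)$ and $\nabla w=O(\rho)$. Take $\omega_m\in C_c^\infty(\Omega_j)$ equal to $1$ where $\rho>1/m$, with $|\nabla^l\omega_m|\leq Cm^l$ for $l=1,2$. For an integrable harmonic $f$ and large $m$,
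$$
0=\langle\Delta(\omega_mw),f\rangle=\int\omega_mf\,dx-\int f\,d\mu+O\Big(\int_{\{\rho\leq1/m\}}|f|\,dx\Big).
$$
Letting $m\to\infty$ completes the proof. \qed

\section{Polynomial curves. Proof of Theorems \ref{thm_polynomials} and \ref{thm_droplets}}\label{sec_polynomials}

Throughout this section $N=2$.

\begin{proof}[Proof of Theorem~\ref{thm_polynomials}]
Take the domains $\Omega_j$ and the measure \eqref{atoms} just constructed. By Lemma~\ref{lem_position}, the open set $O=\bigcap\Omega_j$ is connected. Join every $a_l$ to $0$ by an arc in $O$. Let $O'$ be a connected open neighborhood of the union of these arcs, relatively compact in $O$. The function
$$
F(z)=-\frac1{2\pi}\sum_lc_l\log\left(1-\frac{a_l}z\right)
$$
has a holomorphic branch near $\ov\C\setminus O'$ that vanishes at infinity, and $U^\mu=\mu(\C)\Gamma+\re F$.

By Runge's theorem, there are polynomials $p_m$ with $p_m(0)=0$ such that
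$$
q_m(z)=\re\big(p_m(1/z)-F(z)\big)\to0
$$
uniformly on $\ov\C\setminus O'$. Let $\omega$ be a smooth function equal to $0$ near $\ov{O'}$ and to $1$ outside a compact subset of $O$. The functions $\tau_m=-\Delta(\omega q_m)$ are supported in that compact set and tend to zero uniformly. Since $\omega q_m$ vanishes at infinity, $U^{\tau_m}=\omega q_m$.

Fix a small $\ep$ and then a large $m$. The domains $\Omega_j'=\Omega_j\oplus(\ep\delta_0+\tau_m)$ are distinct analytic Jordan domains. By \eqref{absorb}, outside $\Omega_j'$ we have
$$
U^{\Omega_j'}(z)=R(z):=(\mu(\C)+\ep)\Gamma(z)+\re p_m(1/z).
$$
The expansion at infinity shows that all the $\Omega_j'$ have the same moments.

We finish with the reflection argument of \cite{AS}. The function
$$
S_j=\ov z-4\partial_z\big(R-U^{\Omega_j'}\big)
$$
is holomorphic in $\Omega_j'\setminus\{0\}$ and equals $\ov z$ on the boundary. It has a pole at $0$, whose order $d$ does not depend on $j$. Let $f_j:\mathbb D\to\Omega_j'$ be the normalized conformal map. The formula
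\begin{equation}\label{reflection}
\ov{f_j(1/\ov\zeta)}=S_j(f_j(\zeta))
\end{equation}
holds for $|\zeta|=1$, and it continues $f_j$ to an entire function with a pole of order $d$ at infinity. So $f_j$ is a polynomial of degree $d$. It is univalent near $\ov{\mathbb D}$ because $\partial\Omega_j'$ is an analytic Jordan curve.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_droplets}]
We first record the exterior form of \eqref{absorb}. Let $E$ be an unbounded regular domain with complement $L$, and let $q\in C_c^\infty(\C)$ be harmonic near $L$. Suppose that Proposition~\ref{prop_layer} applies to $\nu=\ep\delta_\infty+\Delta q$, and let $L'$ be the complement of $E\oplus\nu$. Then $w-(U^{L'}-U^L-q)$ is harmonic in $\C$ and grows at most logarithmically, so it is constant. Hence
\begin{equation}\label{absorb_exterior}
|L'|=|L|-\ep,\qquad U^{L'}=U^L+q+\const\quad\text{on }L' .
\end{equation}

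Apply Proposition~\ref{prop_keyholes} to the exterior of the disc. Denote the resulting domains by $E_j$ and their complements by $L_j$. The signed measure $\lambda=dA-\mu$ has compact support, and $\Delta w_j=\lambda-\chi_{L_j}$. Since $w_j$ is bounded,
$$
|L_j|=\lambda(\C),\qquad w_j=U^{L_j}-U^\lambda+\const .
$$
The measure $\mu$ vanishes in the interior of each $L_j$. So $u=U^\lambda+|z|^2/4$ is harmonic in the union of these interiors, and
\begin{equation}\label{interior}
U^{L_j}=u-\frac{|z|^2}4+\const\qquad\text{on }L_j .
\end{equation}

Replace each $E_j$ by $E_j\oplus\ep_1\delta_\infty$, keeping the notation. By \eqref{absorb_exterior}, the areas remain equal and \eqref{interior} still holds. Now $u$ is harmonic in a neighborhood of $L=\bigcup L_j$.

By Lemma~\ref{lem_position}, the connected compact set $L$ has connected complement. So it has a Jordan neighborhood on which $u$ is the real part of a holomorphic function. Fix a smooth $\omega$ with compact support in this neighborhood and equal to $1$ near $L$. For a polynomial $V$ with $V(0)=0$, put
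$$
q_V=\omega\cdot\left(\tfrac12\re V+u(0)-u\right).
$$
The function $\Delta q_V$ is supported in a fixed compact subset of $\bigcap E_j$. By Runge's theorem, $\|\Delta q_V\|$ can be made arbitrarily small.

Let $\delta$ be given by Proposition~\ref{prop_layer} for the domains $E_j$, with $\sigma=\delta_\infty$. For large $d$, the conditions
$$
0<\ep<\delta,\qquad\|\Delta q_V\|<\ep\delta,\qquad\deg V=d+1
$$
define a nonempty open set of pairs $(\ep,V)$. Writing $\pi t_0=|L_j|-\ep$ and expanding $V$ as in \eqref{potential}, we obtain the open set $\mathcal T$.

For such a pair, let $\Omega_j$ be the interior of the complement of $E_j\oplus(\ep\delta_\infty+\Delta q_V)$. These are distinct analytic Jordan domains of area $\pi t_0$, and they contain the origin by (P2). By \eqref{absorb_exterior} and \eqref{interior}, there are constants $b_j$ such that
\begin{equation}\label{EL}
W_j:=4U^{\Omega_j}+|z|^2-2\re V-b_j=0\qquad\text{on }\ov\Omega_j .
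\end{equation}

Differentiating \eqref{EL}, we find that on $\partial\Omega_j$
$$
\ov z=S_j(z):=V'(z)+\frac1\pi\int_{\Omega_j}\frac{dA(s)}{z-s}.
$$
The last term is holomorphic outside $\ov\Omega_j$ and is $O(1/z)$ at infinity. Moving the contour to infinity gives \eqref{moments}. Formula \eqref{reflection}, applied to the exterior conformal map, continues that map to $\C\setminus\{0\}$ with a pole of order $d$ at $0$. So $\partial\Omega_j$ is a polynomial curve of degree $d$.

Outside $\ov\Omega_j$ we have $\Delta W_j=4$, with zero Cauchy data on the boundary. Hence $W_j\sim2\dist(z,\Omega_j)^2$ near the boundary, and $W_j>0$ on $D_j\setminus\ov\Omega_j$ for a thin closed Jordan neighborhood $D_j$ of $\ov\Omega_j$ with smooth boundary. Let $\mu_j=(\pi t_0)^{-1}\chi_{\Omega_j}dA$. Together with \eqref{EL}, this says that
$$
2\int\log\frac1{|z-s|}\,d\mu_j(s)+\mathcal V(z)
$$
is constant on $\supp\mu_j$ and larger on the rest of $D_j$. These conditions characterize the equilibrium measure of $D_j$ in the field $\mathcal V$ \cite[Theorem I.3.3]{ST}. The eigenvalue distribution of \eqref{model} converges to the equilibrium measure \cite[Theorem 4.1]{EF}, see also \cite{HM}.
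\end{proof}

\section{Tunnels. Proof of Theorems \ref{thm_infinite}, \ref{thm_star} and \ref{thm_density}}\label{sec_tunnels}

All sets in this section are bounded. We no longer keep track of a positive measure, which makes the construction more flexible.

\subsection{Surgery on an equipotential pair}

Let $\Omega$ be a regular set, and let $\ell$ be a smooth compact arc that meets $\partial\Omega$ exactly at its two ends, transversally. \emph{Surgery along $\ell$} means removing from $\Omega$ a thin tube around $\ell$ if the arc runs inside $\Omega$, or adding such a tube if it runs outside, and then rounding the corners.

If $\ell$ joins two different components of $\partial\Omega$, surgery merges them into one. Suppose that $\Omega$ is a regular domain $D$ with disjoint closed smooth balls removed, and that each ball is joined to $\partial D$ by one tunnel. Then the result is the image of $D$ under a diffeomorphism of $\R^N$, because each tunnel with its cavity is an inflated finger.

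By a \emph{bump} at $z\in\partial\Omega$ we mean the set gained by pushing $\partial\Omega$ smoothly outwards in a small neighborhood of $z$.

\begin{lem}\label{lem_surgery}
Let $\Omega_1,\Omega_2$ be equipotential regular sets, with $\Omega_2$ connected. Consider finitely many disjoint arcs as above for $\Omega_1$, all contained in $\Omega_2$. One can perform surgery along these arcs and add one bump in such a way that the resulting set $\Omega_1'$ is equipotential with
$$
\Omega_2'=\Omega_2\oplus\nu,\qquad \nu=\chi_{\Omega_1'}-\chi_{\Omega_1}.
$$
The measure $\nu$ can be supported in any given neighborhood of the arcs. Its total variation and the thickening can be made arbitrarily small.
\end{lem}

\begin{proof}
Let $K\subset\Omega_2$ be a small compact neighborhood of the arcs. Choose a point $z\in\partial\Omega_1$ in the interior of $K$ and off the arcs. Let $\delta$ be given by Proposition~\ref{prop_layer} for $\Omega_2$ and $\sigma=\delta_z$.

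Take a bump of volume $\ep<\delta$ within distance $\delta/2$ of $z$, and then tubes of total volume less than $\ep\delta/2$, all inside $K$. Then $\nu$ satisfies \eqref{admissible}. Since $\Omega_1$ has changed only inside $\Omega_2$, we have $\Omega_1'\cup\Omega_2'\supset\Omega_1\cup\Omega_2$. So outside $\Omega_1'\cup\Omega_2'$, by \eqref{absorb},
\[
U^{\Omega_1'}=U^{\Omega_1}+U^\nu=U^{\Omega_2}+U^\nu=U^{\Omega_2'} .\qedhere
\]
\end{proof}

If two equipotential regular domains have a common point $p$, then their thickenings by $\ep\delta_p$ are again equipotential. So analytic boundaries can always be obtained at the end of a construction.

\begin{lem}\label{lem_split}
Let $D$ be a smooth ball and $V$ an open set that meets $\partial D$. There are equipotential smooth balls $E,F$ and a signed measure $\nu$, with compact support in $V$ and arbitrarily small total variation, such that:
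\begin{enumerate}[label=(\roman*)]
\item $V\cap E\cap\partial F$ and $V\cap F\cap\partial E$ are nonempty;
\item for $X=E$ and $X=F$, we have $D\subset X\cup V$, and $U^X=U^D+U^\nu$ outside $X\cup V$.
\end{enumerate}
\end{lem}

\begin{proof}
Shrinking $V$, we may assume that $V\cap D$ is connected. Choose distinct points $y_1,y_2\in V\cap\partial D$. Choose $x_1,x_2\in V\cap D$ on the inner normals at these points, so close to the boundary that
$$
P(x_1,y_1)>P(x_2,y_1),\qquad P(x_2,y_2)>P(x_1,y_2).
$$
Let $H_j$ be the closed ball of small volume $\ep$ centered at $x_j$, and put
$$
\Omega_j=(D\oplus\chi_{H_j})\setminus H_j .
$$
By \eqref{absorb}, $U^{\Omega_j}=U^D$ outside $\Omega_j\cup H_j$. Since $H_1\subset\Omega_2$ and $H_2\subset\Omega_1$, the two domains are equipotential.

By Proposition~\ref{prop_layer}(a), the outer boundary of $\Omega_1$ lies in $\Omega_2$ near $y_2$, and the outer boundary of $\Omega_2$ lies in $\Omega_1$ near $y_1$. Join $\partial H_1$ to the first of these pieces, and $\partial H_2$ to the second, by disjoint arcs running through $V\cap\Omega_1\cap\Omega_2$.

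Apply Lemma~\ref{lem_surgery} to $\Omega_1$ and the first arc. Prolong the second arc across the new thin layer, and apply the lemma again with the roles exchanged. We obtain equipotential smooth balls $E$ and $F$ that satisfy (i). Property (ii) holds with $\nu$ the sum of the two measures from Lemma~\ref{lem_surgery}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_infinite}}

Let $D_1$ be the unit ball and $V_1$ a ball centered on its boundary. Given $D_m$ and $V_m$, let $E_m,F_m,\nu_m$ be provided by Lemma~\ref{lem_split}. Choose a ball $V_{m+1}$, centered at a point $z_m\in\partial F_m$, with $\ov V_{m+1}\subset V_m\cap E_m$. Let $D_{m+1}$ be $F_m$ together with a bump $b_m\subset V_{m+1}$ at $z_m$. Define
$$
\rho_m=\chi_{b_m}+\sum_{l>m}\big(\nu_l+\chi_{b_l}\big),\qquad\Omega_m=E_m\oplus\rho_m .
$$

To make this legitimate, let $\delta_m$ be the constant of Proposition~\ref{prop_layer} for $E_m$, $K=\ov V_{m+1}$ and the unit mass at $z_m$. Here we take $\eta$ so small that the thickenings of $E_m$ do not contain $V_m$, which is possible by Lemma~\ref{lem_split}(i). We choose $b_m$ of volume $\ep_m<\delta_m$, within distance $\delta_m/2$ of $z_m$. At every later stage $l$ we require that $\nu_l+\chi_{b_l}$ have total variation less than $2^{-l}\ep_m\delta_m$. Each stage is subject to finitely many such requirements, and $\rho_m$ satisfies \eqref{admissible}. So every $\Omega_m$ is an analytic ball.

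Let $i<j$. Then $\Omega_i\supset V_{i+1}\supset V_j$, whereas $\Omega_j\not\supset V_j$. Hence the domains are distinct.

Now take $x\notin\Omega_i\cup\Omega_j$. This point lies outside $E_i$, outside $E_j$, and outside $V_l$ for all $l>i$. Using Lemma~\ref{lem_split}(ii) and $F_{l-1}\subset D_l$, we find by downward induction that $x\notin F_l$ for $i\leq l<j$. So at the point $x$,
\begin{align*}
U^{E_j}&=U^{D_j}+U^{\nu_j},\\
U^{D_{l+1}}&=U^{D_l}+U^{\nu_l}+U^{b_l},\qquad i<l<j,\\
U^{D_{i+1}}&=U^{E_i}+U^{b_i}.
\end{align*}
The last line uses that $E_i$ and $F_i$ are equipotential. Adding these identities gives $U^{E_j}+U^{\rho_j}=U^{E_i}+U^{\rho_i}$ at $x$. By \eqref{absorb}, this means $U^{\Omega_j}(x)=U^{\Omega_i}(x)$. \qed

\subsection{Proof of Theorem \ref{thm_star}}

Let $B_1$ be the un it ball, $e$ a unit vector and $p=-e/2$. Consider the truncated cone
$$
C=\left\{x\in\ov B_1\;:\;|x-p|\geq\tfrac14,\ \angle(x-p,e)\leq\tfrac\pi6\right\}.
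$$
Its interior contains the closed ball of radius $1/5$ about the origin, and $x\cdot e>0$ on $C\cap\partial B_1$.

Let $\psi$ be a smooth radial function supported in $\{|x|<1/10\}$, with $\int\psi\,dx=|B_1|$. Put $B_2=B_1+te$ and $f=\psi(\cdot-te)-\psi$. We fix $t>0$ so small that $C\cup\{p\}\subset B_2$, $\supp f\subset C$ and $|f|\leq1/8$. By the mean value property,
\begin{equation}\label{two_balls}
U^{B_2}=U^{B_1}+U^f\qquad\text{outside }B_1\cup B_2 .
\end{equation}

Write $B_1=\{p+s\omega:|\omega|=1,\ 0\leq s<r(\omega)\}$. Let $\zeta$ be a smooth function on the unit sphere, with values in $[0,1]$ and support in the cap $\angle(\omega,e)<\pi/6$. Set
$$
\Omega_1=\left\{p+s\omega\;:\;0\leq s<(1-\zeta(\omega))\,r(\omega)+\tfrac14\zeta(\omega)\right\}.
$$
This is a smooth ball whose boundary is transversal to all rays from $p$.

Let $\zeta$ run through a sequence that takes only the values $0$ and $1$ outside sets of vanishing measure, and that converges weakly to $1/4$ on the cap. Then $\chi_{B_1\setminus\Omega_1}\to\frac14\chi_C$ weakly. So $\Omega_1$ has limiting density $3/4$ in $C$, while $\frac18\leq\frac14+f\leq\frac38$ there. Using Vitali's covering theorem in each cube of a fine grid, we find finite unions $H\subset\Omega_1\cap C$ of disjoint closed balls with $\chi_H\to\frac14\chi_C+f$ weakly.

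Let $H_0$ be the closed ball of volume $\ep$ centered at $p$, and put
$$
\nu=\chi_{H_0}+\big(\chi_H-f-\chi_{B_1\setminus\Omega_1}\big).
$$
The term in parentheses is supported in $C$ and tends to zero weakly. We fix a small $\ep$ and then go far enough in the sequence. Proposition~\ref{prop_layer} then applies to $B_2$ with $\sigma=\delta_p$, and gives a layer thinner than $t/2$. Set
$$
\Omega_2=(B_2\oplus\nu)\setminus(H\cup H_0).
$$
Then $\Omega_1\cup\Omega_2=B_1\cup(B_2\oplus\nu)$. Outside this set, \eqref{absorb} and \eqref{two_balls} give
$$
U^{\Omega_2}=U^{B_2}-U^f-U^{B_1\setminus\Omega_1}=U^{\Omega_1}.
$$

All the cavities of $\Omega_2$ lie in the star-shaped domain $\Omega_1\cap B_2$. Near $(t-1)e$, the outer boundary of $\Omega_2$ lies in $\Omega_1$. We can therefore join the cavities to that part of the boundary, one after another, by disjoint arcs in $\Omega_1$. This is possible in the plane as well, since a cut from a cavity to the outer boundary does not disconnect a domain.

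By Lemma~\ref{lem_surgery}, surgery along these arcs turns $\Omega_2$ into a smooth ball that is equipotential with a small thickening of $\Omega_1$. That thickening is still transversal to the rays from $p$. It contains $p$, which lies outside the closure of the other domain. A last thickening of both domains makes their boundaries analytic. \qed

\subsection{Proof of Theorem \ref{thm_density}}

Assume (ii), and take a sequence of pairs whose characteristic functions converge almost everywhere to $\chi_{A_1}$ and $\chi_{A_2}$. Their potentials converge locally uniformly. Almost every point outside $A_1\cup A_2$ eventually lies outside both domains, and (i) follows.

Now assume (i). Put $u=U^{A_1}-U^{A_2}$ and $f=\chi_{A_1}-\chi_{A_2}=-\Delta u$.

\emph{Step 1: we cut off $u$.}
Let $W$ be the open set where $|u|+|\nabla u|\neq0$. The gradient of a Sobolev function vanishes almost everywhere on a level set. Applying this to $u$ and to $\nabla u$, we see that $W\subset A_1\cup A_2$ up to a null set, and that $f=0$ almost everywhere outside $W$. In particular, $\ov W\subset B$.

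Let $\rho$ be a smooth regularization of the distance to $\R^N\setminus W$. Since $\nabla u$ is log-Lipschitz,
$$
|\nabla u|\leq C\rho\log\frac1\rho,\qquad|u|\leq C\rho^2\log\frac1\rho
$$
for small $\rho$. We use the cut-off of Ahlfors and Hedberg \cite{Hed},
$$
\omega_m=\zeta\left(\frac1m\log\log\frac1\rho\right).
$$
Here $0\leq\zeta\leq1$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and we put $\omega_m=1$ where $\rho\geq1$. Then $\omega_m\in C_c^\infty(W)$, and $|\nabla^l\omega_m|\leq C/(m\rho^l|\log\rho|)$ for $l=1,2$. So $-\Delta(\omega_mu)=\omega_mf+O(1/m)$ uniformly.

Put $\varphi=(1-C'/m)\,\omega_mu$, with a suitable constant $C'$ and large $m$. This function has compact support in $W$. The function $\tilde f=-\Delta\varphi$ satisfies $|\tilde f|\leq1$, and it is as close to $f$ in $L^1$ as we wish.

\emph{Step 2: we construct a regular equipotential pair.}
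Choose a regular domain $G$ with $\supp\varphi\subset G$ and $\ov G\subset B$, such that $|G\triangle(A_1\cup A_2)|$ is small. Connectedness is obtained by adding thin tubes. Let $K_0\subset G$ be a compact neighborhood of $\supp\varphi$.

On each component of $\partial G$ choose two distinct points. Place a unit mass on the inner normal at each of them, very close to the boundary and outside $K_0$. Let $\sigma_1$ be the sum of the masses near the first points, and $\sigma_2$ the sum of those near the second points. Put $g_j(y)=\int P(x,y)\,d\sigma_j(x)$. Then $g_1-g_2$ takes both signs on every component of $\partial G$. Let $H_j^0$ be the union of the closed balls of small volume $\ep_0$ centered at the atoms of $\sigma_j$.

Since $\tilde f_++\tilde f_-\leq1$, Vitali's theorem in the cubes of a fine grid gives finite unions $H_1,H_2\subset K_0$ of closed balls, all disjoint, such that
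$$
\chi_{H_1}\to\tilde f_-,\qquad\chi_{H_2}\to\tilde f_+
$$
weakly-$*$ in $L^\infty$ as the grid is refined. Put
$$
\nu_1=\chi_{H_1^0}+\big(\chi_{H_1}-\chi_{H_2}+\tilde f\big),\qquad\nu_2=\chi_{H_2^0}.
$$
For small $\ep_0$, and then a fine enough grid, Proposition~\ref{prop_layer} applies to $\nu_j$ with $\sigma=\sigma_j$. Define
$$
\Omega_j=(G\oplus\nu_j)\setminus(H_j\cup H_j^0),\qquad j=1,2 .
$$
Their union is $(G\oplus\nu_1)\cup(G\oplus\nu_2)$. Outside it, $U^{\tilde f}=\varphi=0$, and both potentials equal $U^G-U^{H_2}$. So the pair is equipotential.

Each $\Omega_j$ is a regular domain, and it meets every component of the boundary of the other. For the spheres this holds because the balls are disjoint. For the remaining components it follows from Proposition~\ref{prop_layer}(a), because $g_1-g_2$ takes both signs on each component of $\partial G$.

Since $f_-=\chi_{A_2\setminus A_1}$ takes only the values $0$ and $1$, weak convergence gives
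$$
\int|\chi_{H_1}-f_-|\,dx=\int\big(f_-(1-\chi_{H_1})+(1-f_-)\chi_{H_1}\big)\,dx\longrightarrow\int|\tilde f_--f_-|\,dx .
$$
The limit is small. So $\Omega_1$ is close in measure to $(A_1\cup A_2)\setminus(A_2\setminus A_1)=A_1$. In the same way, $\Omega_2$ is close to $A_2$.

\emph{Step 3: we make both boundaries connected.}
Suppose that $\partial\Omega_1$ is disconnected. Since $\Omega_2$ is connected and meets all of its components, some smooth arc in $\Omega_2$, transversal to $\partial\Omega_1$, joins two of them. A suitable subarc joins two different components and has no other point on $\partial\Omega_1$. Applying Lemma~\ref{lem_surgery} to this subarc reduces the number of components of $\partial\Omega_1$ by one.

After this operation, $\Omega_2$ is still connected and still meets every component of $\partial\Omega_1$. Also, $\Omega_1$ still meets every component of $\partial\Omega_2$, because the surgery takes place away from $\partial\Omega_2$ and the new layer is thin. So after finitely many steps $\partial\Omega_1$ is connected. By the Jordan--Brouwer separation theorem, $\Omega_1$ is then a solid domain.

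We now exchange the roles and repeat. From here on $\Omega_1$ is only thickened, so it stays solid, and $\Omega_2$ becomes solid too. The domains are distinct and intersect, since $\Omega_1$ meets $\partial\Omega_2$. A last thickening of both makes their boundaries analytic. All the changes in this step have arbitrarily small volume and can be kept inside $B$. This proves (ii). \qed

\end{document}
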